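\documentclass[12pt,letterpaper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{thm}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sO}{\mathscr{O}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\td}{td}

\title[Koll\'ar's inequality for compact bases]
{Koll\'ar's Euler characteristic conjecture holds for compact bases of smooth families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Koll\'ar conjectured that $\chi(B,\omega_B)\geq 0$ for every projective
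manifold $B$ with generically large fundamental group
\cite[Chapter 18]{Kol95}. This is known if $B$ has maximal Albanese dimension
\cite{GL87}, if it is K\"ahler hyperbolic \cite{Gro91}, or if $\pi_1(B)$ has a
generically large linear representation \cite{DW24}. A natural class to test it
on is formed by the bases of maximally varying families of manifolds with
semi-ample canonical sheaves. These are of general type \cite{VZ02,CP15,PS17},
and they are expected to be hyperbolic in a topological sense too \cite{LSZ21}.
If the family has a generically finite period map, then its monodromy is a
representation to which \cite{DW24} applies. For an arbitrary family no such
representation is known.

In this note we prove Koll\'ar's inequality for all of these bases, provided
they are compact. No Torelli type hypothesis is needed. The proof also shows
that they are essential manifolds, and it obstructs positive scalar curvature on
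them.

We work in the following setting.

\begin{notation}
\label{notation:family}
Let $B$ be a connected complex projective manifold of dimension $d\geq 1$, and
let $f\colon X\to B$ be a smooth projective morphism with connected fibers of
dimension $n$, such that $\omega_{X/B}$ is $f$-semi-ample. Assume that $f$ has
maximal variation, that is, $\Var f=d$ in the sense of \cite{Vie83,Kaw85}.
\end{notation}

For example, $B$ can be any projective manifold with a generically finite
morphism to the moduli stack of canonically polarized manifolds. Recall that a
closed oriented manifold is \emph{rationally essential} if its fundamental class
has non-zero image in the rational homology of its fundamental group.

\begin{thm}
\label{thm:main}
For $B$ as in Notation \ref{notation:family} the following hold.
\begin{enumerate}
\item\label{itm:chi} $\chi(B,\omega_B)\geq 0$. More generally, if $\sN$ is a nef
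line bundle on $B$ and $h\colon Y\to B$ is a generically finite surjective
morphism from a connected projective manifold, then
\[
 \chi(Y,\omega_Y\otimes h^*\sN)\ \geq\ \chi(B,\omega_B\otimes\sN)\ \geq\ 0 .
\]
\item\label{itm:essential} $B$ is rationally essential.
\item\label{itm:psc} A closed spin manifold that has a map of non-zero degree to
$B$ carries no Riemannian metric of positive scalar curvature.
\end{enumerate}
\end{thm}

These properties do not follow from $B$ being of general type. A resolution of a
general hypersurface of degree $46$ in $\mathbb{P}(4,5,6,7,23)$ is of general
type and has $\chi(\omega)=-1$ \cite{IF00}, and a simply connected manifold is
never essential. We do not prove that $\chi(B,\omega_B)$ is strictly positive,
nor do we treat non-compact bases or Koll\'ar's conjecture for other manifolds.

The proof finds a nef and big class on $B$ that comes from $\pi_1(B)$. For this
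we count pseudo-holomorphic sections of the family over smooth spheres in $B$.
These counts are due to Seidel \cite{Sei97}, and their use to split the
cohomology of a fibration is due to Lalonde, McDuff and Polterovich
\cite{LMP99,McD00}. The closest earlier statements are McDuff's, who derived
multiplicative splittings under vanishing assumptions on Gromov--Witten
invariants; see also \cite{McD10}. In place of those assumptions we use the
nefness of the canonical class, together with the Lefschetz argument of
Blanchard and Deligne. The passage from such a class to Euler characteristics is
Gromov's twisting method \cite{Gro91}, which Eyssidieux developed for adjoint
linear systems \cite{Eys99}.

\section{Technicalities}

We begin with the positivity properties of the family.

\begin{lem}
\label{lem:positivity}
Let $f$ be as in Notation \ref{notation:family}, and let $A$ be an ample divisor
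on $B$. Then $K_{X/B}$ is nef, and $K_{X/B}\sim_{\bQ}\varepsilon f^*A+G$ for
some rational $\varepsilon>0$ and some effective $\bQ$-divisor $G$.
\end{lem}

\begin{proof}
The sheaves $f_*\omega_{X/B}^m$ are nef vector bundles for $m\geq1$
\cite[Chapter 6]{Vie95}, \cite{Fuj16}. For divisible enough $m$, the line bundle
$\omega_{X/B}^m$ is a quotient of $f^*f_*\omega^m_{X/B}$, so it is nef.

As the variation is maximal, $f_*\omega_{X/B}^m$ is non-zero and big for some $m$
\cite[Theorem 1.1]{Kaw85}, \cite[Theorem 3.5]{Vie83}. That is,
$\Sym^a(f_*\omega^m_{X/B})\otimes\sO_B(-A)$ is generically generated by global
sections for some $a>0$. The multiplication map
$\Sym^a(f_*\omega^m_{X/B})\to f_*\omega^{am}_{X/B}$ is non-zero at the generic
point. Hence $amK_{X/B}-f^*A$ has a non-zero section.
\end{proof}

\begin{notation}
\label{notation:kappa}
Fix an ample divisor $H$ on $X$, and let $\nu$ be the Kodaira dimension of a
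fiber $M$ of $f$. Since $K_M$ is semi-ample,
\[
 K_M^{\nu}\cdot H|_M^{n-\nu}>0
 \qquad\text{and}\qquad
 K_M^{\nu+1}=0\in H^{2\nu+2}(M,\bQ).
\]
In particular $\nu$ does not depend on the fiber. Define the divisor class
\[
 \kappa:=f_*\bigl(K_{X/B}^{\nu+1}\cdot H^{n-\nu}\bigr)\in H^2(B,\bQ).
\]
\end{notation}

\begin{lem}
\label{lem:big}
The class $\kappa$ is nef and big.
\end{lem}

\begin{proof}
The degree of $\kappa$ on a curve $C\subseteq B$ is an intersection number of
nef divisors on $f^{-1}(C)$, so it is non-negative. Next, Lemma
\ref{lem:positivity} and the projection formula give
\[
 \kappa=
 \underbrace{\varepsilon\,(K_M^\nu\cdot H|_M^{n-\nu})\,A}_{\text{ample}}
 \ +\
 \underbrace{f_*\bigl(G\cdot K_{X/B}^{\nu}\cdot H^{n-\nu}\bigr)}_{\text{pseudo-effective}} .
\]
The second summand is pseudo-effective because it is the limit, as
$\delta\to0^+$, of the effective classes obtained by putting the ample class
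$K_{X/B}+\delta H$ in place of $K_{X/B}$. So $\kappa$ is big.
\end{proof}

Our next goal is to show that $\kappa$ vanishes on spheres. We need a standard
fact from linear algebra.

\begin{lem}
\label{lem:Lefschetz}
Let $V=\bigoplus_{j=0}^{2n}V^j$ be a finite dimensional graded vector space, and
let $a$ be an endomorphism of degree $2$ such that
$a^{n-j}\colon V^j\to V^{2n-j}$ is bijective for all $j\leq n$. Then every
homogeneous endomorphism $\phi$ of negative degree that commutes with $a$ is
zero.
\end{lem}

\begin{proof}
By the Lefschetz decomposition it is enough to show that $\phi(x)=0$ when
$x\in V^j$, $j\leq n$ and $a^{n-j+1}x=0$. We have $a^{n-j+1}\phi(x)=0$, and
$\phi(x)\in V^{j'}$ for some $j'<j$. Since $n-j+1\leq n-j'$, the map $a^{n-j+1}$
is injective on $V^{j'}$.
\end{proof}

\begin{notation}
\label{notation:sphere}
Let $g\colon S^2\to B$ be a smooth map, and let $\pi\colon P\to S^2$ be the
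pull-back of $f$ as a smooth fiber bundle. Let $i\colon M\to P$ be the inclusion
of a fiber, $u\in H^2(P,\bQ)$ its Poincar\'e dual, and $K\in H^2(P,\bQ)$ the
pull-back of $K_{X/B}$.

Let $\eta$ be the pull-back to $P$ of a K\"ahler form representing $H$. Split
$TP$ into the vertical bundle and its $\eta$-orthogonal complement. Define an
almost complex structure $J$ by using the given complex structures of the fibers
on the first summand, and the lift of the complex structure of $S^2$ on the
second. If $\rho$ is an area form of total area $1$ on $S^2$ and $c\gg 0$ is an
integer, then $\Omega:=\eta+c\,\pi^*\rho$ is an integral symplectic form
compatible with $J$. We have $c_1(P)=2u-K$.

The map $\pi$ is $J$-holomorphic, and each of its fibers is a projective
manifold with nef canonical class. So the class $\beta$ of a connected
$J$-holomorphic curve in $P$ satisfies
\begin{equation}
\label{eq:effective}
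 u\cdot\beta\geq0,\qquad\text{and}\qquad
 K\cdot \beta\geq 0\ \text{ if }\ u\cdot\beta=0 .
\end{equation}

We write $\langle x,y,z\rangle_\beta$ for the genus zero Gromov--Witten
invariants of a closed symplectic manifold \cite{FO99,LT98}. We use their usual
properties: they vanish in classes containing no stable map, they satisfy the
dimension and divisor axioms, and they define a graded commutative and
associative quantum product.

Set $\Lambda:=\bQ((T))$, and let $V_P$ and $V_M$ be the even cohomology of $P$
and $M$ with coefficients in $\Lambda$. For $D\in H^2(P,\bQ)$ define
endomorphisms $A_D$ and $C_D$ of $V_P$, and $a_D$ of $V_M$, by
\begin{align*}
 \int_P A_D(x)\,y&=\sum_{u\cdot\beta=0}\langle D,x,y\rangle^P_\beta\,T^{\Omega\cdot\beta},\\
 \int_P C_D(x)\,y&=\sum_{u\cdot\beta=1}\langle D,x,y\rangle^P_\beta\,T^{\Omega\cdot\beta},\\
 \int_M a_D(x)\,y&=\sum_{\beta}\langle i^*D,x,y\rangle^M_\beta\,T^{\eta\cdot\beta}.
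\end{align*}
These sums converge by Gromov compactness. Finally, put
\[
 \Phi:=C_u\, i_*\colon V_M\to V_P,\qquad \Psi:=i^*\Phi\colon V_M\to V_M .
\]
\end{notation}

The closed form $\eta$ makes $\pi$ a Hamiltonian fibration, so the following
results apply to it.

\begin{lem}[{\cite[\S1]{McD00}, after \cite{Sei97,LMP99}}]
\label{lem:Seidel}
With Notation \ref{notation:sphere}:
\begin{enumerate}
\item\label{itm:fiber} $A_D\,i_*=i_*\,a_D$ and $i^*A_D=a_D\,i^*$;
\item\label{itm:invertible} $\Psi$ is an isomorphism.
\end{enumerate}
\end{lem}

Part \eqref{itm:fiber} is the identity
$\langle i_*x,y,z\rangle^P=\langle x,i^*y,i^*z\rangle^M$ for classes of curves in
the fibers. In part \eqref{itm:invertible}, $\Psi$ is a power of $T$ times the
Seidel automorphism of the fibration, with the Novikov ring specialized by
$\beta\mapsto T^{\eta\cdot\beta}$.

\begin{lem}
\label{lem:sphere}
With Notation \ref{notation:sphere}, $K^{\nu+1}=0$ in $H^*(P,\bQ)$.
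Consequently, $\kappa$ vanishes on $\pi_2(B)$.
\end{lem}

\begin{proof}
\emph{Step 1: an intertwining relation.}
Weight the class $\beta$ by $T^{\Omega\cdot\beta}s^{u\cdot\beta}$ in the quantum
product of $P$, where $s$ is a new variable. By \eqref{eq:effective} no negative
powers of $s$ occur. Modulo $s^2$, quantum multiplication by $D$ is then
$A_D+sC_D$. By the divisor axiom $A_u$ is the cup product with $u$, so
$A_u=i_*i^*$. Quantum multiplications by $D$ and by $u$ commute, and the
coefficient of $s$ in this identity is
\[
 A_DC_u+C_D\,i_*i^*=C_uA_D+i_*i^*C_D .
\]
Compose on the right with $i_*$. Using $i^*i_*=0$ and Lemma
\ref{lem:Seidel}\eqref{itm:fiber}, we obtain
\begin{equation}
\label{eq:intertwine}
 A_D\Phi=\Phi\, a_D+i_*\,(i^*C_D\,i_*).
\end{equation}

For each of these operators, let an index $k$ denote the contribution of the
classes with $K\cdot\beta=k$. By the dimension axiom, $A_{D,k}$ and $a_{D,k}$ are
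homogeneous of degree $2k+2$, while $\Phi_k$, $\Psi_k$ and $i^*C_{D,k}i_*$ are
homogeneous of degree $2k$. In particular, only finitely many $k$ occur. By
\eqref{eq:effective},
\begin{equation}
\label{eq:nonnegative}
 A_{D,k}=0\quad\text{and}\quad a_{D,k}=0\qquad\text{for } k<0 .
\end{equation}
The divisor axiom shows that $A_{K,0}$ and $a_{K,0}$ are the cup products with
$K$ and $K_M$, and that
\begin{equation}
\label{eq:divisor}
 i^*C_{K,k}\,i_*=k\,\Psi_k,\qquad
 i^*C_{\Omega,k}\,i_*=T\frac{d\Psi_k}{dT}.
\end{equation}
The operator $a:=a_{\Omega,0}$ is defined over $\bQ[[T]]$, and modulo $T$ it is
the cup product with a K\"ahler class of $M$. By the hard Lefschetz theorem,
Lemma \ref{lem:Lefschetz} applies to $(V_M,a)$.

\emph{Step 2: $\Psi_k=0$ for $k<0$, and $\Psi_0$ is invertible.}
Applying $i^*$ to \eqref{eq:intertwine} gives $a_\Omega\Psi=\Psi a_\Omega$. Let
$k$ be the least index with $\Psi_k\neq0$. By \eqref{eq:nonnegative}, the part
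of degree $2k+2$ of this equation is $a\Psi_k=\Psi_ka$. So $k\geq0$ by Lemma
\ref{lem:Lefschetz}. Thus $\Psi$ is block triangular with respect to the
grading, with diagonal part $\Psi_0$. It is invertible by Lemma
\ref{lem:Seidel}\eqref{itm:invertible}, hence so is $\Psi_0$.

\emph{Step 3: $\Phi_k=0$ for $k<0$.}
Let $k$ be the least index with $\Phi_k\neq0$, and suppose that $k<0$. The map
$i_*$ is injective on $V_M$, because $\Psi$ is. Its image is $\ker i^*$, by the
Wang sequence of $\pi$. Since $i^*\Phi_k=\Psi_k=0$, we can write
$\Phi_k=i_*\phi$, where $\phi$ is an endomorphism of $V_M$ of degree $2k-2$.

Take the part of degree $2k+2$ of \eqref{eq:intertwine} for $D=\Omega$. By
\eqref{eq:nonnegative}, \eqref{eq:divisor} and Step 2 it reads
$A_{\Omega,0}\Phi_k=\Phi_k\,a$. By Lemma \ref{lem:Seidel}\eqref{itm:fiber} and
the injectivity of $i_*$, this means that $a\phi=\phi a$. Lemma
\ref{lem:Lefschetz} gives $\phi=0$, a contradiction.

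\emph{Step 4: conclusion.}
Take the part of degree $2$ of \eqref{eq:intertwine} for $D=K$. By
\eqref{eq:nonnegative}, \eqref{eq:divisor} and Step 3 it reads
\[
 K\cup\Phi_0(x)=\Phi_0(K_M\cup x)\qquad\text{for all } x\in V_M .
\]
The element $\Phi_0(1)\in H^0(P,\Lambda)=\Lambda$ restricts to $\Psi_0(1)$, so it
is non-zero by Step 2. Applying the last equation $\nu+1$ times, we get
\[
 \Phi_0(1)\cdot K^{\nu+1}=\Phi_0(K_M^{\nu+1})=0 .
\]
Hence $K^{\nu+1}=0$. Integration along the fibers commutes with pull-back, so
$\int_{S^2}g^*\kappa=\int_PK^{\nu+1}[\eta]^{n-\nu}=0$. Every element of
$\pi_2(B)$ is represented by a smooth map $g$.
\end{proof}

It remains to collect the analytic tools. They exploit the fact that on the
universal cover every real multiple of $\kappa$ is the curvature of a line
bundle.

\begin{notation}
\label{notation:cover}
Let $\widetilde B\to B$ be the universal cover, $\Gamma:=\pi_1(B)$, and let
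$\theta$ be a closed real $(1,1)$-form representing $\kappa$. By the Hurewicz
theorem $H_2(\widetilde B,\bZ)=\pi_2(B)$. So, by Lemma \ref{lem:sphere}, the lift
of $\theta$ is equal to $d\alpha$ for a real $1$-form $\alpha$ on
$\widetilde B$.

For $t\in\bR$, let $\sL_t$ be the trivial Hermitian line bundle on $\widetilde B$
with the connection $d-2\pi\sqrt{-1}\,t\alpha$. Its first Chern form is the lift
of $t\theta$. This has type $(1,1)$, so $\sL_t$ is holomorphic. The form
$\gamma^*\alpha-\alpha$ is exact for every $\gamma\in\Gamma$. Therefore each
$\gamma$ lifts to a unitary automorphism of $\sL_t$ preserving the connection,
and these lifts form a central extension of $\Gamma$ by $U(1)$.

Given a smooth map $h\colon Y\to B$ from a closed oriented Riemannian manifold,
set $\widetilde Y:=Y\times_B\widetilde B$, and write $\sL_t$ also for the
pull-back to $\widetilde Y$.
\end{notation}

We use Gromov's version of the $L^2$-index theorem of Atiyah. If $\widetilde Y$
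is disconnected, it is to be applied to one component.

\begin{lem}[{\cite{Ati76}, \cite[\S2.3]{Gro91}}]
\label{lem:index}
With Notation \ref{notation:cover}, let $\mathcal{D}$ be a $\bZ/2$-graded Dirac
operator on $Y$, with Atiyah--Singer index class $I(\mathcal{D})$. Let
$\sH_t^\pm$ be the even and odd parts of the $L^2$-kernel of its lift to
$\widetilde Y$ twisted by $\sL_t$. If $(e_j)$ is an orthonormal basis of
$\sH_t^\pm$, then $\sum_j|e_j|^2$ descends to a smooth function on $Y$. Denoting
its integral by $\dim_\Gamma\sH_t^\pm$, we have
\[
 \dim_\Gamma\sH_t^+-\dim_\Gamma\sH_t^-=\int_Y I(\mathcal{D})\,e^{t\,h^*\kappa}.
\]
\end{lem}

\begin{lem}
\label{lem:vanishing}
Let $h\colon Y\to B$ and $\sN$ be as in Theorem \ref{thm:main}\eqref{itm:chi}.
Fix a K\"ahler metric on $Y$ and a smooth Hermitian metric on $\sN$. If $t>0$ is
rational and $q>0$, then every $L^2$ harmonic $(d,q)$-form on $\widetilde Y$ with
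values in $h^*\sN\otimes\sL_t$ is zero.
\end{lem}

\begin{proof}
By Lemma \ref{lem:big}, the class $h^*(c_1(\sN)+t\kappa)$ is nef and big. So
there is an effective divisor $E$ on $Y$ such that subtracting $E/m$ from it
gives an ample class for all $m\gg0$ \cite[Example 2.2.19]{Laz04}. Let $s_E$ be
the canonical section of $\sO_Y(E)$ and $\theta_\sN$ the first Chern form of
$\sN$. By the Poincar\'e--Lelong formula and the $\partial\bar\partial$-lemma,
there is a function $\varphi$ on $Y$, differing from $\frac1m\log|s_E|^2$ by a
smooth function, such that the current
\[
 h^*(\theta_\sN+t\theta)+\frac{\sqrt{-1}}{2\pi}\,\partial\bar\partial\varphi
\]
dominates a positive multiple of the K\"ahler form. The function $\varphi$ is
bounded above, and we take $m$ so large that $e^{-\varphi}$ is integrable. We
write $\varphi$ for its lift to $\widetilde Y$ as well.

Let $\xi$ be a form as in the statement. Choose a relatively compact fundamental
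domain $F\subseteq\widetilde Y$ and a relatively compact neighborhood $F'$ of its
closure. The Laplacian commutes with the unitary lifts of the elements of
$\Gamma$. Hence the interior elliptic estimate
$\sup_{\gamma F}|\xi|^2\leq C\int_{\gamma F'}|\xi|^2$ holds with $C$ independent
of $\gamma$. The sets $\gamma F'$ have bounded overlap, so
\[
 \int_{\widetilde Y}|\xi|^2e^{-\varphi}\ \leq\
 C\int_Ye^{-\varphi}\cdot\sum_{\gamma\in\Gamma}\int_{\gamma F'}|\xi|^2\ <\ \infty .
\]
Since $\widetilde Y$ is complete, $\xi$ is $\bar\partial$-closed, and it is
orthogonal to every $L^2$ form $\bar\partial\zeta$ with $\zeta\in L^2$. On the
other hand, Demailly's existence theorem for singular weights on complete
K\"ahler manifolds \cite[Th\'eor\`eme 5.1]{Dem82} gives $\xi=\bar\partial\zeta$
with $\int|\zeta|^2e^{-\varphi}<\infty$. As $\varphi$ is bounded above,
$\zeta\in L^2$. So $\xi=0$.
\end{proof}

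\section{The proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For \eqref{itm:chi}, consider the polynomial
\[
 p_Y(t):=\int_Y e^{K_Y+h^*c_1(\sN)+t\,h^*\kappa}\,\td(Y),
\]
and define $p_B(t)$ in the same way using the identity of $B$. By Riemann--Roch,
their values at $0$ are the two Euler characteristics in the statement.

Let $t>0$ be rational. Denote by $\sH_Y$ the space of $L^2$ holomorphic $d$-forms
on $\widetilde Y$ with values in $h^*\sN\otimes\sL_t$, and define $\sH_B$
likewise. Apply Lemma \ref{lem:index} to $\bar\partial+\bar\partial^*$ on forms
of type $(d,\bullet)$. By Lemma \ref{lem:vanishing} only the forms of type
$(d,0)$ contribute, so
\[
 p_Y(t)=\dim_\Gamma\sH_Y,\qquad p_B(t)=\dim_\Gamma\sH_B\geq0 .
\]
The measure $|e|^2\,d\mathrm{vol}$ attached to a $(d,0)$-form $e$ does not depend
on the K\"ahler metric, and it commutes with pull-back. So, if $(e_j)$ is an
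orthonormal basis of $\sH_B$, then the forms $h^*e_j/\sqrt{\deg h}$ are
orthonormal in $\sH_Y$. Completing them to a basis, we find
\[
 p_Y(t)\ \geq\ \frac1{\deg h}\int_Y\sum_j|h^*e_j|^2
 \ =\ \int_B\sum_j|e_j|^2\ =\ p_B(t).
\]
Letting $t\to0^+$ gives $p_Y(0)\geq p_B(0)\geq0$.

For \eqref{itm:essential}, let $\tau\colon B\to K(\Gamma,1)$ be the classifying
map. Hopf's exact sequence
\[
 0\longrightarrow H^2(\Gamma,\bQ)\overset{\tau^*}{\longrightarrow}H^2(B,\bQ)
 \longrightarrow\Hom(\pi_2(B),\bQ)
\]
and Lemma \ref{lem:sphere} give a class $x$ with $\tau^*x=\kappa$. By Lemma
\ref{lem:big}, $\langle x^d,\tau_*[B]\rangle=\kappa^d>0$. So $\tau_*[B]\neq0$.

For \eqref{itm:psc}, let $h\colon Y\to B$ be a smooth map from a closed spin
manifold of real dimension $2d$ with positive scalar curvature. The curvature of
$\sL_t$ on $\widetilde Y$ is bounded by a constant times $|t|$. For small $|t|$,
the Lichnerowicz formula therefore shows that the spin Dirac operator twisted by
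$\sL_t$ has no $L^2$-kernel. By Lemma \ref{lem:index}, the polynomial
$\int_Y\widehat A(Y)\,e^{t\,h^*\kappa}$ vanishes near $t=0$, hence identically.
Its coefficient of $t^d$ is $\deg h\cdot\kappa^d/d!$, so $\deg h=0$.
\end{proof}

\begin{remark}
The class $x$ also shows that $B$ satisfies the hypothesis of Koll\'ar's
conjecture. Let $Z$ be a resolution of a positive dimensional subvariety through
a general point of $B$. The pull-back of $\kappa=\tau^*x$ to $Z$ is big, and in
particular non-zero. A finite group has no rational cohomology in degree $2$, so
the image of $\pi_1(Z)$ in $\Gamma$ is infinite.
\end{remark}

\end{document}
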